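# The Tannakian group of crystalline representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to isomorphism, the affine group scheme over $\mathbb Q_p$ whose representations are the crystalline representations of a finite extension of $\mathbb Q_p$. Its reductive quotient is a fibre product, over a group given by Lubin–Tate theory, of continuum many copies of each member of a list in which Frobenius plays no role. Its unipotent radical is free. The main step solves crystalline embedding problems with simply connected kernel and prescribed Hodge type, without enlarging the base field or the coefficient field.

*Mathematics Subject Classification:* 11F80, 11S20, 14L15, 18M25.

*Keywords:* crystalline representations, filtered modules, Tannakian categories, embedding problems.

## Introduction

Fix a prime $p$ and an extension $K$ of $\mathbb Q_p$ of degree $d=ef$, where $e$ is the ramification index. Let $\Gamma_K$ be its absolute Galois group and $K_0$ its maximal unramified subfield, with Frobenius $\sigma$. Let $C$ be an algebraic closure of $\mathbb Q_p$, with $v(p)=1$, and put $\Sigma=\mathrm{Hom}_{\mathbb Q_p}(K,C)$. The coefficient field $E\subset C$ is either finite over $\mathbb Q_p$ or equal to $C$. Unadorned tensor products are over $\mathbb Q_p$, and $\mathfrak c$ is the cardinal of the continuum. Semisimple groups are connected, but reductive groups need not be.

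The crystalline $E$-representations of $\Gamma_K$ form a Tannakian category. Let $\mathcal G$ be its group, for the forgetful fibre functor. A homomorphism from $\mathcal G$ to an algebraic group $G$ is then the same as a crystalline representation $\Gamma_K\to G(E)$. Changing $E$ only extends the scalars of $\mathcal G$.

The archimedean counterpart of $\mathcal G$ is the group of real mixed Hodge structures, which Deligne [De] showed to be the semidirect product of a free pro-unipotent group by $\mathrm{Res}_{\mathbb C/\mathbb R}\mathbb G_m$. The study of the $p$-adic group goes back to Serre [Se] and Fontaine [Fo], and several of its features are known.

- Its abelian part is given by Lubin–Tate theory.
- For an algebraically closed residue field, Wintenberger [Wi] proved that its semisimple part is simply connected. Related lifting theorems, for central kernels, are in [Co].
- Its extension groups were computed by Bloch and Kato [BK].
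- Crystalline representations with large monodromy were constructed by Chen [Ch] and by Gleason, Lim and Xu [GLX], over suitable extensions of the completed maximal unramified field.

Anschütz [An] studies the analogous group for Breuil–Kisin–Fargues modules. These results leave open the question of what group $\mathcal G$ is. The missing information is which simple factors occur over the given field $K$, in which rational forms, how often, and how they are attached to the abelian part.

To state the answer, let $\mathcal T$ be the largest quotient of $\mathcal G$ whose identity component is a pro-torus. It is built from relative Weil groups in §1.3. The functor $D_{\rm cris}$ gives a $\mathcal T$-torsor $P_{\mathcal T}$ over $K_0\otimes E$, with a filtration $F_{\mathcal T}$ over $K\otimes E$.

**Definition.** A *block* is a triple $(G,P,F)$ of the following kind.

- $G$ is an extension of $\mathcal T$ by a simply connected semisimple algebraic group $S\ne1$. We require $S$ to be *minimal*: its only connected subgroups over $E$ that are normal in $G$ are $1$ and $S$.
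- $P$ is a $G$-torsor over $K_0\otimes E$ lifting $P_{\mathcal T}$. We write $S_P$ for the twist of $S$ by $P$.
- $F$ is a filtration on $P$ over $K\otimes E$ which lifts $F_{\mathcal T}$ and is nontrivial on $\mathrm{Lie}\,S$.

Two blocks are *equivalent* if their groups and torsors can be identified, over $\mathcal T$ and $P_{\mathcal T}$, so that the filtrations are conjugate under $S_P(K\otimes C)$.

A block involves no lift of Frobenius and no admissibility condition. A representation $W$ of a fibre product of blocks has filtration jumps at each $\tau\in\Sigma$ (§3.2). Let $h(W)$ be the number of negative jumps, counted with multiplicity and summed over $\Sigma$. For a product $N$ of finite-dimensional vector spaces, let $\mathbb F(N)$ be the free pro-unipotent group on $N$. Its coordinate ring is the shuffle algebra on the continuous dual of $N$.

**Theorem 1.** *Let $\mathcal R$ be the fibre product over $\mathcal T$ of $\mathfrak c$ copies of one block from each equivalence class. For each irreducible representation $W$ of $\mathcal R$, the number*
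$$m(W)=\frac{\dim_E W^{\mathcal R}+h(W)}{\dim_E\mathrm{End}_{\mathcal R}(W)}$$
*is an integer, and there is an isomorphism over $\mathcal T$*
$$\mathcal G\;\simeq\;\mathbb F\Big(\prod_W W^{m(W)}\Big)\rtimes\mathcal R .$$
*Under it, $D_{\rm cris}$ induces on each factor of $\mathcal R$ its given block structure, up to equivalence.*

**Remark.** The theorem holds in particular for $E=\mathbb Q_p$. The isomorphism is not canonical (see Corollary 6.2).

The idea is to realize a given block by choosing first a bounded and very regular Frobenius, and then a very general filtration. Such a Frobenius normalizes only countably many connected subgroups. Baire's theorem therefore provides the filtration over $K$ itself. The result is the following embedding theorem.

**Theorem 2.** *Let $E$ be finite over $\mathbb Q_p$. Let $1\to S\to G\to\bar G\to1$ be an exact sequence of algebraic groups over $E$, with $\bar G^0$ a torus and $S$ semisimple, simply connected and minimal. Let $\bar\rho:\Gamma_K\to\bar G(E)$ be crystalline with Zariski dense image, and let $(\bar P,\bar\varphi,\bar F)$ be its filtered isocrystal. Let $(P,F)$ be a lift of $(\bar P,\bar F)$ to $G$, with $F$ nontrivial on $\mathrm{Lie}\,S$.*

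*Then $\bar\rho$ has a crystalline lift $\rho:\Gamma_K\to G(E)$ with Zariski dense image, whose torsor is $P$ and whose filtration is $S_P(K\otimes C)$-conjugate to $F$. There are $\mathfrak c$ such lifts whose representations on $\mathrm{Lie}\,S$ are pairwise non-isomorphic.*

Over $C$ the list of blocks becomes combinatorial. A *diagram* $\delta$ consists of:

- a pinned simply connected semisimple group $S_\delta$, with maximal torus $T$;
- a pinned automorphism $\theta$ that is transitive on the simple factors;
- dominant cocharacters $(\lambda_\tau)_{\tau\in\Sigma}$ of $T^{\rm ad}$, not all trivial.

In §5 we attach to $\delta$, by a formula, a homomorphism $r_\delta:\mathcal T\to T^{\rm ad}\rtimes\langle\theta\rangle\subset\mathrm{Aut}(S_\delta)$.

**Theorem 3.** *For $E=C$ we have*
$$\mathcal R\simeq\Big(\prod_\delta S_\delta^{\,\mathfrak c}\Big)\rtimes\mathcal T,$$
*where $\mathcal T$ acts on each copy of $S_\delta$ through $r_\delta$. The jumps of a representation of $\mathcal R$ are those of its restriction to $\mathcal T$.*

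In §6 we show that the tensor category of crystalline $\mathbb Q_p$-representations determines $K$, but does not determine the Frobenius slopes of its objects.

## 1. Reminders

### 1.1. Filtered modules

By Colmez and Fontaine [CF], $D_{\rm cris}$ is an exact tensor equivalence from crystalline $E$-representations to weakly admissible filtered $\varphi$-modules over $K_0\otimes E$. Weak admissibility can be tested on $E$-stable subobjects and is unaffected by extending $E$ (see [BM, §3.1.1]).

Over $C$ these modules become linear objects. Fix $\sigma_0:K_0\to C$. Let $V$ be the $\sigma_0$-component of a module over $K_0\otimes C$, and let $\Phi$ be the restriction of $\varphi^f$ to $V$. Identify the other components with $V$ by means of $\varphi,\dots,\varphi^{f-1}$. The module then amounts to a tuple $(V,\Phi,(F_\tau)_{\tau\in\Sigma})$, where each $F_\tau$ is a filtration of $V$.

For a subspace $W$, put $t(F|W)=\sum_i i\dim\mathrm{gr}^i_F W$. If $W$ is $\Phi$-stable, put
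$$\deg W=\sum_\tau t(F_\tau|W)-e\,v(\det\Phi|_W).$$
The module is weakly admissible if $\deg V=0$ and $\deg W\le0$ for all $\Phi$-stable $W$. Equivalently, it is semistable of slope $0$ for $\deg/\dim$.

### 1.2. $G$-structures

Let $G$ be an affine group scheme over $E$. A *filtered $G$-isocrystal* is a triple $(P,\varphi,F)$. Here $P$ is a $G$-torsor over $K_0\otimes E$, $\varphi:\sigma^*P\to P$ is an isomorphism, and $F$ is an exact tensor filtration on the fibre functor defined by $P$ over $K\otimes E$. The triple gives a tensor functor from $\mathrm{Rep}\,G$ to filtered $\varphi$-modules. We call it weakly admissible if all values of this functor are. A crystalline representation into $G(E)$ gives a weakly admissible triple.

Suppose $G$ is algebraic. After extending scalars to $C$ and choosing a point of $P$ above $\sigma_0$, the triple becomes a tuple $(\Phi,(F_\tau))$. Here $\Phi\in G(C)$, and the $F_\tau$ are tensor filtrations of the forgetful functor. Every exact tensor filtration is of the form $F(\lambda)$ for a cocharacter $\lambda$, where $F(\lambda)^i$ is the sum of the weight spaces of weight at least $i$ [Sa, IV.2.4]. If $G^0$ is a torus, $\lambda$ is unique.

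The following lemma is standard (compare [DOR]).

**Lemma 1.1.** *Let $(\Phi,(F_\tau))$ be a tuple in a reductive group $G$ over $C$. There is a rational cocharacter $\nu$ of $G$ such that $F(\nu)$ is the Harder–Narasimhan filtration on every representation. The tuple is weakly admissible if and only if $\nu$ is trivial.*

*Proof.* Multiplying Frobenius by a scalar shifts slopes by an arbitrary rational number. Weakly admissible modules are stable under tensor products, so the same holds for semistable modules. Hence the Harder–Narasimhan filtration is a tensor filtration on $\mathrm{Rep}\,G$. It is exact because $\mathrm{Rep}\,G$ is semisimple. Its indices have bounded denominators because $G$ has a faithful representation. It is therefore split by a rational cocharacter. ∎

We shall use *Kneser's theorem* [Kn]: every torsor under a simply connected semisimple group over a finite extension of $\mathbb Q_p$ is trivial. It shows for instance that the torsor $P$ of a block is determined by $G\to\mathcal T$, since the isomorphisms between two lifts of $P_{\mathcal T}$ form an $S_P$-torsor.

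### 1.3. The group $\mathcal T$

Let $L_n$ be the unramified extension of $K$ of degree $n$. A crystalline representation with trivial filtration is unramified. In particular $\pi_0(\mathcal G)=\varprojlim\mathrm{Gal}(L_n/K)$.

Let $X_n$ be the group of characters $L_n^\times\to\mathcal O_C^\times$ whose restriction to the units has the form $x\mapsto\prod_{\tau:L_n\to C}\tau(x)^{a_\tau}$ with $a_\tau\in\mathbb Z$. Under local class field theory, these are the crystalline characters of $\Gamma_{L_n}$ [Co, Appendix B]. Let $D_n$ be the group of multiplicative type over $E$ with character module $X_n$. Push out the relative Weil group
$$1\to L_n^\times\to W(L_n/K)\to\mathrm{Gal}(L_n/K)\to1$$
along the evaluation map $L_n^\times\to D_n(E)$. This gives an extension $\mathcal T_n$ of $\mathrm{Gal}(L_n/K)$ by $D_n$.

The representations of $\mathcal T_n$ are the crystalline representations whose restriction to $\Gamma_{L_n}$ is a sum of characters over $C$. Every representation of $\mathcal T$ has this property for some $n$. Thus $\mathcal T=\varprojlim\mathcal T_n$.

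## 2. Construction of the lifts

### 2.1. Two lemmas on semisimple groups

In this subsection $S\neq1$ is a semisimple group over $C$, with Lie algebra $\mathfrak s$. Call an automorphism $u$ of $S$ *very regular* if it stabilizes a maximal torus $T$ such that:

- $u$ has finite order on $\mathfrak t=\mathrm{Lie}\,T$;
- on the sum $\mathfrak r$ of the root spaces, the eigenvalues of $u$ are simple and are not roots of unity.

In that case every $u$-stable subspace $W$ of $\mathfrak s$ satisfies
$$W=(W\cap\mathfrak t)\oplus(W\cap\mathfrak r),\tag{1}$$
and there are only finitely many possibilities for $W\cap\mathfrak r$.

**Lemma 2.1.** *Let $\theta$ be an automorphism of $S$. For $s$ outside a countable union of proper closed subsets of $S$, the automorphism $\mathrm{Int}(s)\theta$ is very regular. Its characteristic polynomial on $\mathfrak s$ is a nonconstant function of $s\in S$.*

*Proof.* We may assume that $\theta$ preserves a pinning with torus $T$. Put $T_1=(T^\theta)^0$. No root is trivial on $T_1$, because the sum of the positive coroots is a cocharacter of $T_1$.

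Two roots $\alpha,\beta$ with the same restriction to $T_1$ lie in the same $\theta$-orbit. Indeed, they have the same nonzero $\theta$-average, so $(\beta,\theta^i\alpha)>0$ for some $i$. If $\beta\ne\theta^i\alpha$, their difference would be a root trivial on $T_1$.

For $t\in T_1$, the automorphism $u=\mathrm{Int}(t)\theta$ permutes cyclically the root spaces in the orbit of $\alpha$. Its eigenvalues on their sum are therefore distinct, and each is $\alpha(t)$ times a root of unity. So $u$ is very regular for $t$ outside countably many proper closed subsets $Z_k$ of $T_1$.

Consider $c:S\times T_1\to S\theta$, $(g,t)\mapsto g\,t\theta\,g^{-1}$. At $(1,t)$ with $t\notin\bigcup Z_k$, its differential has image $(1-u)\mathfrak s+\mathfrak t^\theta=\mathfrak s$. So the image of $c$ contains a dense open set. Since $c$ factors through $S/T_1\times T_1$, each $c(S\times Z_k)$ has dimension less than $\dim S$. This proves the first assertion. The second follows from the description of the eigenvalues. ∎

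The next argument is of the kind used in [FW] and [FR]. Let $Y$ be the $S$-orbit of a filtration $F(\lambda)$ of $\mathfrak s$, where $\lambda$ is a cocharacter of $S^{\rm ad}$. For a subspace $W\subset\mathfrak s$, let $t_Y(W)$ be the value taken by $t(F|W)$ on a dense open subset of $Y$.

**Lemma 2.2.** *We have $t_Y(W)\le0$ for all $W$.*

*Proof.* Since $(W\cap F^i)+(W'\cap F^i)\subset(W+W')\cap F^i$, we have
$$t_Y(W+W')+t_Y(W\cap W')\ge t_Y(W)+t_Y(W').$$
So the subspaces on which $t_Y$ is maximal are closed under sums, and there is a largest one. As $t_Y$ is $S$-invariant, this subspace is an ideal. The determinant of $S^{\rm ad}$ on an ideal is trivial, so the maximum is $0$. ∎

### 2.2. Choice of the Frobenius

We now adopt the hypotheses of Theorem 2 and put $\mathfrak s=\mathrm{Lie}\,S_C$.

We use Baire's theorem in the following form. Let $X$ be a smooth, geometrically connected variety over $E$. A proper closed subset of $X_C$ meets the manifold $X(E)$ in a closed nowhere dense set. Hence countably many such subsets cannot cover a nonempty open subset of $X(E)$.

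**Proposition 2.3.** *There is a lift $\varphi:\sigma^*P\to P$ of $\bar\varphi$ such that $\Phi$ is very regular on $S_C$ and its eigenvalues on $\mathfrak s$ are units. Such lifts give $\mathfrak c$ distinct characteristic polynomials on $\mathfrak s$.*

*Proof.* The lifts of $\bar\varphi$ are the points of an $S_P$-torsor over $K_0\otimes E$. By Kneser's theorem there is one, say $\varphi_0$. It induces an automorphism of the simply connected semisimple $E$-group $S'=\mathrm{Res}_{K_0\otimes E/E}S_P$. The other lifts are the $s\varphi_0$ with $s\in S'(E)$.

The Iwahori subgroups of $S'(E)$ are compact and open, form one conjugacy class, and are permuted by automorphisms of $S'$ [Ti]. We may therefore assume that $\varphi_0$ stabilizes an Iwahori subgroup $I$. For $s\in I$, the lift $\varphi=s\varphi_0$ also stabilizes $I$. It then stabilizes $\log I$, which is a compact neighbourhood of $0$ in $\mathrm{Lie}\,S'$ [Bo, III.7.6]. Hence the eigenvalues of $\Phi$ on $\mathfrak s$ are units.

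Fix a point of $P$ above $\sigma_0$, and let $\Phi_0\in G(C)$ correspond to $\varphi_0$. We have
$$\varphi^f=s\,\varphi_0(s)\cdots\varphi_0^{f-1}(s)\,\varphi_0^f .$$
The $\sigma_0$-component of this product involves each of the $f$ coordinates of $s\in S'_C\simeq S_C^f$ exactly once. So $s\mapsto\Phi$ extends to a surjective morphism $S'_C\to S_C\Phi_0$. By Lemma 2.1, $\Phi$ is very regular outside countably many proper closed subsets of $S'_C$. By Baire's theorem, some $s_0\in I$ avoids them all.

Some coefficient $\kappa$ of the characteristic polynomial is nonconstant on $S'_C$. Choose a closed one-dimensional analytic disc in $I$, centred at $s_0$, on which $\kappa$ is nonconstant. A nonzero analytic function on a closed disc has finitely many zeros. So each exceptional subset meets the disc in a finite set, and $\kappa$ has finite fibres on it. This gives $\mathfrak c$ values of $\kappa$. ∎

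### 2.3. Choice of the filtration

Fix $\varphi$ as in Proposition 2.3, with the decomposition $\mathfrak s=\mathfrak t\oplus\mathfrak r$ attached to $\Phi$.

Let $Q$ be the stabilizer of $F$ in $S_P$ over $K\otimes E$. It is a parabolic subgroup. The variety $Y=\mathrm{Res}_{K\otimes E/E}(S_P/Q)$ is smooth and geometrically connected, and has an $E$-point. Its $E$-points are filtrations on $P$ that lift $\bar F$ and are $S_P(K\otimes C)$-conjugate to $F$. We have $Y_C=\prod_\tau Y_\tau$, where each $Y_\tau$ is identified with an orbit of filtrations of $\mathfrak s$, as in Lemma 2.2.

Let $\mathcal H$ be the set of connected subgroups of $S_C^{\rm ad}$ normalized by $\Phi$. This set is countable. Indeed, if $H\in\mathcal H$ has Lie algebra $\mathfrak h$, then (1) applies to $\mathfrak h$, and $\mathfrak h\cap\mathfrak t$ is the Lie algebra of a subtorus of $T^{\rm ad}$.

Each $H\in\mathcal H$ has countably many conjugacy classes of cocharacters. By Baire's theorem we may replace $F$ by a point of $Y(E)$ that satisfies the following two conditions for every $\tau$.

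**(a)** For every $\Phi$-stable subspace $W\subset\mathfrak r$, we have $t(F_\tau|W)=t_{Y_\tau}(W)$.

**(b)** If $H\in\mathcal H$ and the filtration $F_\tau$ of $\mathfrak s$ is split by a cocharacter of $H$, then the orbit $H\cdot F_\tau$ is dense in $Y_\tau$.

### 2.4. Proof of Theorem 2

The *first step* is to show that $(P,\varphi,F)$ is weakly admissible. Let $\nu$ be given by Lemma 1.1. Its image in $\bar G$ is trivial, so it is a rational cocharacter of $S_C$.

Suppose $\nu$ is nontrivial, and let $\mathfrak n\subset\mathfrak s$ be the sum of its positive weight spaces. This is the positive-slope part of the Harder–Narasimhan filtration, so it is $\Phi$-stable and $\deg\mathfrak n>0$. It consists of nilpotent elements, so $\mathfrak n\subset\mathfrak r$ by (1). The eigenvalues of $\Phi$ are units, so (a) and Lemma 2.2 give
$$\deg\mathfrak n=\sum_\tau t_{Y_\tau}(\mathfrak n)\le0,$$
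a contradiction.

The *second step* is to return to Galois representations, as in [RZ, Chapter 1]. By [CF], our triple defines an exact tensor functor from $\mathrm{Rep}\,G$ to crystalline representations, extending the one defined by $\bar\rho$. Its underlying fibre functor $\omega'$ is identified with the forgetful functor $\omega$ on $\mathrm{Rep}\,\bar G$. The tensor isomorphisms $\omega\simeq\omega'$ extending this identification form an $S$-torsor over $E$, which has a point by Kneser's theorem. We obtain a crystalline lift $\rho:\Gamma_K\to G(E)$ of $\bar\rho$ whose triple is $(P,\varphi,F)$.

The *third step* is density. Let $M$ be the Zariski closure of the image of $\rho$. The triple comes from a filtered $M$-isocrystal. So some conjugate $M'$ of $M_C$ contains $\Phi$ and contains cocharacters splitting the $F_\tau$. Let $H\in\mathcal H$ be the image of $M'^0$ under the conjugation map $G_C^0\to S^{\rm ad}_C$. Its Lie algebra $\mathfrak h\subset\mathfrak s$ is a representation of $M'$, hence is weakly admissible. Therefore
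$$\sum_\tau t(F_\tau|\mathfrak h)=0.\tag{2}$$

Let $\lambda_\tau$ be a cocharacter of $H$ splitting $F_\tau$ on $\mathfrak s$. By (b) we have $\mathfrak h+F_\tau^0\mathfrak s=\mathfrak s$. Thus $\lambda_\tau$ has no negative weight on $\mathfrak s/\mathfrak h$. Its weights on $\mathfrak s$ sum to zero, so $t(F_\tau|\mathfrak h)\le0$, with equality only if $\lambda_\tau$ acts trivially on $\mathfrak s/\mathfrak h$. By (2), equality holds for every $\tau$. So $\mathfrak h$ contains all the weight spaces of $\lambda_\tau$ of nonzero weight.

The subalgebra generated by these weight spaces is normalized by the zero weight space, so it is an ideal. It follows that the largest ideal $\mathfrak a$ of $\mathfrak s$ contained in $\mathfrak h$ contains every simple ideal on which some $F_\tau$ is nontrivial. The ideal $\mathfrak a$ is stable under $M'S_C=G_C$. Its complementary ideal is therefore $G_C$-stable, and all its filtrations are trivial.

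The largest ideal with these two properties is stable under $\mathrm{Gal}(C/E)$, and it is not $\mathfrak s$. By minimality of $S$ it is zero. Hence $\mathfrak h=\mathfrak s$.

Since $\bar G^0$ is a torus, the derived group of $M'^0$ lies in $S_C$. It maps onto $S_C^{\rm ad}$, so it equals $S_C$. As $M$ maps onto $\bar G$, we conclude that $M=G$.

Finally, the characteristic polynomial of $\Phi$ on $\mathfrak s$ is an invariant of the Galois representation $\mathrm{Lie}\,S$. So the last assertion of the theorem follows from Proposition 2.3. ∎

## 3. Blocks and the reductive quotient

Let $\mathcal U$ be the pro-unipotent radical of $\mathcal G$, and put $\mathcal G^{\rm red}=\mathcal G/\mathcal U$. Let $\mathcal S$ be the derived group of $(\mathcal G^{\rm red})^0$, so that $\mathcal G^{\rm red}/\mathcal S=\mathcal T$.

### 3.1. Simple connectedness

The next statement is the analogue for $K$ of Wintenberger's theorem [Wi] (see also [Co]). We include the short proof.

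**Proposition 3.1.** *The group $\mathcal S_C$ is a product of simply connected almost simple groups.*

*Proof.* Let $G$ be an algebraic quotient of $\mathcal G_C^{\rm red}$. Choose $n$ such that $\Gamma_{L_n}$ maps into $G^0$. Choose a central extension $G'\to G^0$ by a torus $Z$, such that the derived group of $G'$ is simply connected.

Lift to $G'$ the tuple of $\Gamma_{L_n}\to G^0(C)$. This is possible because both points and cocharacters lift. The cocharacter $\nu$ of Lemma 1.1 then lies in $Z$. Choose $z\in Z(C)$ with $e\,v(\chi(z))=\langle\chi,\nu\rangle$ for every character $\chi$ of $Z$. Replacing $\Phi$ by $z\Phi$ makes the tuple weakly admissible. We get a crystalline lift $\Gamma_{L_n}\to G'(C)$.

Induction from $L_n$ to $K$ preserves crystalline representations. So this lift extends to the Zariski closure of $\Gamma_{L_n}$ in $\mathcal G_C$, which contains $\mathcal G_C^0$. The image of $\mathcal G_C^0$ in $G'$ maps onto $G^0$. It therefore contains $G'^{\rm der}$ and is reductive. Hence $\mathcal S_C\to(G^0)^{\rm der}$ factors through a surjection onto the simply connected cover.

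So $\mathcal S_C$ is a filtered limit of simply connected semisimple groups with surjective transition maps. Each such map is a projection onto a product of factors, and the proposition follows. ∎

### 3.2. Decomposition into blocks

The group $\mathrm{Gal}(C/E)\times\pi_0(\mathcal G)$ permutes the factors of $\mathcal S_C$. The orbits are finite, since each factor survives in some algebraic quotient of $\mathcal G^{\rm red}$. Let $J$ be the set of orbits. Then $\mathcal S=\prod_{j\in J}S_j$, where each $S_j$ is defined over $E$, normal in $\mathcal G^{\rm red}$, and minimal. Put $G_j=\mathcal G^{\rm red}/\prod_{j'\ne j}S_{j'}$. The map
$$\mathcal G^{\rm red}\longrightarrow\prod_{j\in J}{}_{\mathcal T}\;G_j\tag{3}$$
to the fibre product is an isomorphism, because it is one on the kernels of the projections to $\mathcal T$.

The functor $D_{\rm cris}$ equips $G_j$ with a torsor and a filtration. The filtration is nontrivial on $\mathrm{Lie}\,S_j$, since otherwise this representation would be unramified and would have abelian image. So $G_j$ is a block.

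Here is the definition of the jumps used in the introduction. A representation of a fibre product of blocks factors through a finite fibre product of algebraic groups $G_i$ over an algebraic quotient $\bar G$ of $\mathcal T$. Given $\tau$, choose a $C$-point of the $\bar G$-torsor above $\tau$ and lift it to each $G_i$-torsor. Then choose cocharacters of the $G_i$ splitting the filtrations. They all lift the same cocharacter of the torus $\bar G^0$, so they define a cocharacter of the fibre product. The jumps at $\tau$ are its weights.

Other choices, or equivalent blocks, give a conjugate cocharacter. For a representation $W$ of $\mathcal G^{\rm red}$, the isomorphism (3) thus gives
$$h(W)=\dim_E D_{\rm dR}(W)/\mathrm{Fil}^0.\tag{4}$$

**Proposition 3.2.** *Each equivalence class of blocks contains $G_j$ for exactly $\mathfrak c$ indices $j$. Hence $\mathcal G^{\rm red}\simeq\mathcal R$.*

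*Proof.* The representations $\mathrm{Lie}\,S_j$ are pairwise non-isomorphic, and there are only $\mathfrak c$ isomorphism classes of filtered modules. So $|J|\le\mathfrak c$.

Let $(G,P,F)$ be a block with kernel $S$. Since $S$ is algebraic, it embeds in an algebraic quotient $G_1$ of $G$. Then $G=G_1\times_{\bar G}\mathcal T$, where $\bar G=G_1/S$. Apply Theorem 2 to $G_1$ and to the images of $P$ and $F$. If $E=C$, first descend these data to a finite extension of $\mathbb Q_p$.

Each lift $\rho$ gives a surjection $\mathcal G^{\rm red}\to G$ over $\mathcal T$. It induces the given block structure up to equivalence, because a torsor or filtration for $G$ is determined by its compatible images for $G_1$ and $\mathcal T$.

The restriction $\mathcal S\to S$ is surjective and $S$ is simply connected, so it is a projection onto a product of factors. By minimality this product is a single $S_j$. Thus $G_j$ is equivalent to $(G,P,F)$, and $\mathrm{Lie}\,S_j$ is the representation of $\Gamma_K$ on $\mathrm{Lie}\,S$ defined by $\rho$. Theorem 2 therefore provides $\mathfrak c$ distinct indices $j$. ∎

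## 4. End of the proof of Theorem 1

It remains to describe $\mathcal U$. We combine [BK] with the usual cohomological criterion for freeness (compare [LM]). Cohomology of group schemes means Hochschild cohomology. The group $H^2$ classifies extensions by a representation, since torsors under vector groups over affine schemes are trivial.

For a crystalline representation $V$, the group $H^1(\mathcal G,V)$ of crystalline extensions is $H^1_f(K,V)$. By [BK, Corollary 3.8.4] there is a functorial exact sequence
$$0\to V^{\Gamma_K}\to D_{\rm cris}(V)\to D_{\rm cris}(V)\oplus D_{\rm dR}(V)/\mathrm{Fil}^0\to H^1(\mathcal G,V)\to0.\tag{5}$$

**Lemma 4.1.** *We have $H^2(\mathcal G,V)=0$.*

*Proof.* The two middle terms of (5) are exact functors of $V$, so $H^1(\mathcal G,-)$ preserves surjections. A class in $H^2(\mathcal G,V)$ dies in an injective comodule containing $V$, hence in some finite-dimensional $V'\supset V$. It then comes from $H^1(\mathcal G,V'/V)$. This group is a quotient of $H^1(\mathcal G,V')$, so the class is zero. ∎

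**Lemma 4.2.** *The projection $\mathcal G\to\mathcal G^{\rm red}\simeq\mathcal R$ has a section.*

*Proof.* Let $(\mathcal U_n)$ be the closed lower central series of $\mathcal U$, so that $\mathcal G=\varprojlim\mathcal G/\mathcal U_n$. Since $\mathrm{Rep}\,\mathcal R$ is semisimple, each $\mathcal U_n/\mathcal U_{n+1}$ is a product of irreducible representations $W$, and $H^2(\mathcal R,W)=0$. A section with values in $\mathcal G/\mathcal U_n$ therefore lifts to $\mathcal G/\mathcal U_{n+1}$. Pass to the limit. ∎

Write $\mathcal G=\mathcal U\rtimes\mathcal R$ and $N=\mathcal U^{\rm ab}$. For a representation $W$ of $\mathcal R$ we have $H^1(\mathcal G,W)=\mathrm{Hom}_{\mathcal R}(N,W)$. By (4) and (5), this space has dimension $\dim W^{\mathcal R}+h(W)$. Hence $m(W)$ is an integer and $N\simeq\prod_W W^{m(W)}$.

Choose a continuous $\mathcal R$-equivariant section of $\mathrm{Lie}\,\mathcal U\to N$. It defines an equivariant homomorphism $\mathbb F(N)\to\mathcal U$ that is an isomorphism on abelianizations. This homomorphism is surjective, and its kernel $A$ lies in the derived group of $\mathbb F(N)$.

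Suppose $A\ne1$. Then $A/[\mathbb F(N),A]$ is nonzero, so it has an irreducible quotient $W=A/A'$. The group $(\mathbb F(N)/A')\rtimes\mathcal R$ is an extension of $\mathcal G$ by $W$, which splits by Lemma 4.1. Since $W$ is central in $\mathbb F(N)/A'$, we get $\mathbb F(N)/A'\simeq W\times\mathcal U$. This is impossible, because $W$ lies in the derived group. So $A=1$, and Theorem 1 is proved. ∎

## 5. The group over $C$

In this section $E=C$, and $\varpi\in C$ satisfies $\varpi^e=p$.

### 5.1. The block of a diagram

Let $\delta=(S,\theta,(\lambda_\tau))$ be a diagram, and put $B=T^{\rm ad}\rtimes\langle\theta\rangle$. Consider the tuple in $B$
$$\Phi_\delta=\Big(\prod_\tau\lambda_\tau(\varpi)\Big)\theta,\qquad F_\tau=F(\lambda_\tau).$$
Its cocharacter $\nu$ is $\theta$-invariant, because $\Phi_\delta$ preserves $F(\nu)$. Each $\theta$-invariant character of $T^{\rm ad}$ extends to a character of $B$ of degree $0$, so it pairs trivially with $\nu$. Thus $\nu$ is trivial and the tuple is weakly admissible. It defines $r_\delta:\mathcal T\to B$, up to conjugation.

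The group $S\rtimes_{r_\delta}\mathcal T$, with the torsor and filtration induced from its subgroup $\mathcal T$, is a block. We denote it by $G_\delta$.

### 5.2. Proof of Theorem 3

There are countably many diagrams up to isomorphism, and $\aleph_0\cdot\mathfrak c=\mathfrak c$. So it is enough to show that every block is equivalent to some $G_\delta$.

Write the group of the block as $G_1\times_{\bar G}\mathcal T$, as in Proposition 3.2. Choosing a lift of $\bar\varphi$ gives a tuple $(\Phi,(F_\tau))$ in $G_1$. Without changing the equivalence class, we may multiply $\Phi$ by an element of $S(C)$, and conjugate each $F_\tau$ by an element of $S(C)$. The image of $\Phi$ generates $\pi_0(G_1)=\pi_0(\bar G)$, because this group is a finite unramified quotient of $\Gamma_K$.

Pin $S$, with maximal torus $T$, and let $M\subset G_1$ be the normalizer of the Borel pair. Then $M$ is an extension of $\bar G$ by $T$, and $M^0$ is a maximal torus of $G_1^0$. Let $\theta$ be the pinned automorphism in the outer class of $\Phi$. It is transitive on the simple factors, by minimality.

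We may arrange that each $F_\tau$ is split by a cocharacter of $M^0$ whose image $\lambda_\tau$ in $T^{\rm ad}$ is dominant. This defines a diagram $\delta$. We may also arrange that $\Phi$ lies in $M$ and acts on $S$ as $\Phi_\delta$.

We now have a tuple in $M$ whose images in $B$ and in $\bar G$ are weakly admissible. The map $M\to B\times\bar G$ has finite kernel, so the tuple is weakly admissible by Lemma 1.1. Torsors over $C$ are trivial, so the second step of §2.4 gives a lift $\mathcal G\to M$ of $\mathcal G\to\bar G$. It factors through $\mathcal T$, since $M^0$ is a torus.

This lift is a section of the block, and it induces the torsor and the class of the filtration. Through it, $\mathcal T$ acts on $S$ by a conjugate of $r_\delta$. The block is therefore equivalent to $G_\delta$. ∎

## 6. What the category remembers

### 6.1. Two consequences

**Proposition 6.1.** *If the categories of crystalline $\mathbb Q_p$-representations of $K$ and $K'$ are equivalent as $\mathbb Q_p$-linear tensor categories, then $K\simeq K'$.*

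*Proof.* The category determines the group $X_1$ of its one-dimensional objects over $C$, with the action of $\mathrm{Gal}(C/\mathbb Q_p)$. By (5) it also determines the function
$$h(\chi)=\dim\mathrm{Ext}^1(1,\chi)-\dim\mathrm{Hom}(1,\chi).$$
The jumps define an equivariant surjection $X_1\to\mathbb Z^\Sigma$. The monoid $\{\chi:h(\chi)=0\}$ is the inverse image of $\mathbb N^\Sigma$, so its quotient by its invertible elements is $\mathbb N^\Sigma$. The indecomposable elements of this quotient form the Galois set $\Sigma$, which determines $K$. ∎

On the other hand, the category has a very large group of autoequivalences.

**Corollary 6.2.** *Let $\rho,\rho':\mathcal G\to G$ be two lifts satisfying the conclusion of Theorem 2 for the same data. Then $\rho'=\rho\circ\alpha$ for some automorphism $\alpha$ of $\mathcal G$ over $\mathcal T$.*

*Proof.* The two lifts identify the same block with factors $G_j$ and $G_{j'}$ of (3). Exchange these factors by the resulting isomorphism, or apply it as an automorphism if $j=j'$. This gives an automorphism $\alpha$ of $\mathcal R$ with $\rho'=\rho\circ\alpha$. It preserves the jumps, hence the function $m$. By Theorem 1 it extends to $\mathcal G$. ∎

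### 6.2. Examples

*Frobenius slopes.* Take $K=E=\mathbb Q_p$, an integer $k\ge2$, and a nonzero $a\in p\mathbb Z_p$. Let $V_{k,a}$ be the absolutely irreducible crystalline representation with jumps $0,k-1$ and Frobenius polynomial $X^2-aX+p^{k-1}$.

Its image is Zariski dense in $GL_2$. Otherwise the identity component of its closure would be a noncentral torus. Then $V_{k,a}$ would be induced from $L_2$ over $C$, which forces $a=0$.

The determinant and the jumps do not depend on $a$. By Corollary 6.2, for any nonzero $a,b\in p\mathbb Z_p$, some tensor autoequivalence of the crystalline category sends $V_{k,a}$ to $V_{k,b}$. For $k\geq 5$, taking $a=p$ and $b=p^2$ changes the Frobenius slopes.

*Inner forms.* Take $E=\mathbb Q_p$. Let $D$ be the quaternion division algebra over $\mathbb Q_p$, and let $\chi:\Gamma_K\to\mathbb Q_p^\times$ be a crystalline character of infinite order, with jump $w$. Consider the reduced norm $D^\times\to\mathbb G_m$, with $\bar\rho=\chi$. The torsor $\bar P$ is trivial by Hilbert's Theorem 90, so its unique lift $P$ is trivial.

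If $d$ is odd, $SL_1(D)$ stays anisotropic over $K$, and this extension underlies no block. If $d$ is even, then $D\otimes K\simeq M_2(K)$, and every pair of integers $i<j$ with $i+j=w$ defines a block. Each of these occurs $\mathfrak c$ times in $\mathcal G$.
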